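\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\nCM}{nCM}
\DeclareMathOperator{\Kos}{Kos}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\cO}{\mathcal O}
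\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Arithmetic Macaulayfication]{Arithmetic Macaulayfication along the non-Cohen-Macaulay locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13H10, 14M05; Secondary 13A30, 13D45, 14B05}
\keywords{arithmetic Macaulayfication, normal Macaulayfication, Rees module, local cohomology, d\'ecalage}

\begin{abstract}
We prove that a coherent sheaf on a Noetherian scheme has an arithmetic Macaulayfication if and only if it is unmixed and its support is CM-excellent, and that the ideal can then be chosen to vanish exactly on the non-Cohen-Macaulay locus. On a normal excellent scheme the ideal can be chosen so that its Rees algebra is normal as well as Cohen-Macaulay. Consequently every reduced quasi-excellent Noetherian scheme has a normal Macaulayfication which is an isomorphism over the normal Cohen-Macaulay locus and has no higher direct images of the structure sheaf. The proofs rest on the d\'ecalage of a Koszul complex and use no earlier Macaulayfication theorem.
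\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a Noetherian scheme, $\cM$ a coherent sheaf and $\cI$ a coherent ideal on $X$. The Rees module $\cR(\cI,\cM)=\bigoplus_{n\geq0}\cI^n\cM t^n$ is a module over the Rees algebra $\cR(\cI)=\bigoplus_{n\geq 0}\cI^nt^n$. It is called an \emph{arithmetic Macaulayfication} of $\cM$ if it is Cohen-Macaulay and $V(\cI)$ contains no generic point of $\Supp\cM$. For $\cM=\cO_X$, the blowing up $\pi:Y\to X$ of such an ideal is a Macaulayfication, that is, a proper birational morphism from a Cohen-Macaulay scheme. It has the further property $\mathbf R\pi_*\cO_Y=\cO_X$.

Macaulayfications were introduced by Faltings \cite{Fa} and constructed in arbitrary dimension by Kawasaki \cite{K1}. Kawasaki also characterized the rings which have an arithmetic Macaulayfication \cite{K2,K3}, and N.~T.~Cuong and D.~T.~Cuong did so for modules over a local ring \cite[Theorem 1.1]{CC}. These constructions use products of ideals generated by parts of a p-standard sequence, and in general they blow up points which are already Cohen-Macaulay. \v Cesnavi\v cius \cite{Ce} obtained Macaulayfications which preserve the Cohen-Macaulay locus, but his theorem gives neither a Cohen-Macaulay Rees algebra nor the vanishing of higher direct images.

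In another direction, MacBrough \cite{MB} has recently extended work of Brodmann \cite{Br} on normal Macaulayfications. He constructs them for reduced schemes which are separated, flat and of finite type over an infinite field or a discrete valuation ring of mixed characteristic. In the quasi-projective case he also obtains $R^i\pi_*\cO_Y=0$ for $i>0$.

We show that all these requirements can be met at once, on Noetherian schemes which need not be affine or of finite dimension. Following \cite{Ce}, a Noetherian scheme is \emph{CM-excellent} if it is universally catenary, the formal fibers of its local rings are Cohen-Macaulay, and each integral closed subscheme has a non-empty Cohen-Macaulay open subset. Excellent schemes are CM-excellent. We call $\cM$ \emph{unmixed} if $\dim\cO_{X,x}/\fp=\dim\cM_x$ for all $x$ and all associated primes $\fp$ of $\cM_x$. The non-Cohen-Macaulay locus of $\cM$ is denoted by $\nCM(\cM)$. Our first result is the following.

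\begin{theorem}\label{main1}
Let $\cM$ be a coherent sheaf on a Noetherian scheme $X$. The following statements are equivalent:
\begin{enumerate}[(a)]
\item $\cM$ has an arithmetic Macaulayfication.
\item $\cM$ is unmixed and $\Supp\cM$ is CM-excellent.
\item There is a coherent ideal $\cI$ such that $\cR(\cI,\cM)$ is Cohen-Macaulay and $V(\cI)=\nCM(\cM)$.
\end{enumerate}
\end{theorem}

The center in (c) is the smallest possible, because $\cR(\cI,\cM)=\cM[t]$ outside $V(\cI)$. Theorem \ref{main1} is deduced from a statement about several sheaves, whose supports may differ.

\begin{theorem}\label{main2}
Let $X$ be a CM-excellent Noetherian scheme and let $\cM_1,\ldots,\cM_s$ be unmixed coherent sheaves on $X$. Let $Z$ be a closed subset which contains every $\nCM(\cM_j)$ and contains no associated point of any $\cM_j$. Then there is a coherent ideal $\cI$ with $V(\cI)=Z$ such that every $\cR(\cI,\cM_j)$ is Cohen-Macaulay. On the blowing up $\pi:Y\to X$ of $\cI$, the strict transform $\cF_j$ of $\cM_j$ is Cohen-Macaulay and $\mathbf R\pi_*\cF_j=\cM_j$.
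\end{theorem}

Our second main result adds normality.

\begin{theorem}\label{main3}
Let $X$ be a normal Noetherian scheme which is CM-excellent and Nagata, for instance normal and excellent. Let $Z$ be a nowhere dense closed subset containing $\nCM(\cO_X)$. Then there is a coherent ideal $\cI$ with $V(\cI)=Z$ such that $\cR(\cI)$ is normal and Cohen-Macaulay. The blowing up $\pi:Y\to X$ of $\cI$ is an isomorphism outside $Z$, the scheme $Y$ is normal and Cohen-Macaulay, and $\mathbf R\pi_*\cO_Y=\cO_X$.
\end{theorem}

Compared with the result of \cite{MB} quoted above, this needs no base ring and no quasi-projectivity, and it prescribes the center. It yields normal Macaulayfications of all reduced quasi-excellent Noetherian schemes (Corollary \ref{normalmac}). The ideals in these theorems cannot be chosen functorially (Example \ref{nonfunctorial}).

As in \cite{Ce}, Noetherian induction reduces the problem to a local ring $(R,\fm)$ with an ideal $I$ which is already suitable on the punctured spectrum, and one makes the closed fiber of the blowing up a divisor. The new step is to replace $I$ by
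$$J=(f_1,\ldots,f_u)+\fm^cI^k,\qquad f_i\in I^k,\quad 1\ll c\ll k.$$
For a module of dimension $d$ we take $u=d$; for normality we take $u=d-1$ and normalize. As in the work of Faltings and Kawasaki, the integer $c$ comes from annihilators of local cohomology. We exploit it through Deligne's d\'ecalage \cite[1.3.3]{De}, whose effect on torsion is familiar from \cite[\S8]{BO}.

The paper is arranged as follows. Section \ref{s2} proves that certain maps between local cohomology modules of Rees modules vanish. Section \ref{s3} turns this into the Cohen-Macaulayness of a module over $\cR(J)$ (Theorem \ref{key}). Theorems \ref{main1} and \ref{main2} are proved in Section \ref{s4}, and Theorem \ref{main3} in Section \ref{s5}.

\section{Local cohomology of Rees modules}\label{s2}

In Sections \ref{s2} and \ref{s3}, $(R,\fm)$ is a Noetherian local ring, $M\neq0$ is a finitely generated module of dimension $d$, and $I$ is an ideal contained in no minimal prime of $M$. We put
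$$A=\cR(I),\qquad \fM=\fm+A_+,\qquad N=\cR(I,M),\qquad \pi:Y=\Proj A\to\Spec R,$$
and we let $\cF$ be the sheaf on $Y$ associated with $N$. Local cohomology of a complex means hypercohomology.

We have $\dim N=d+1$. The graded module $N$ is Cohen-Macaulay if and only if $N_\fM$ is, that is, $H^s_\fM(N)=0$ for $s\leq d$ (see \cite[Exercise 2.1.27]{BH}). For a complex $L$ of graded $A$-modules, $\RG_\fM(L)=\RG_\fm\RG_{A_+}(L)$, and there are natural exact triangles
\begin{equation}\label{triangle}
\RG_{A_+}(L)_q\longrightarrow L_q\longrightarrow\RG(Y,\widetilde L(q)),\qquad q\in\mathbb Z.
\end{equation}
If $H^0_\fm(M)=0$, then $\fm$ contains an $N$-regular element and $\dim N/\fm N\leq d$. In that case the closed fiber of $\Supp\cF\to\Spec R$ has dimension at most $d-1$.

The first lemma is well known, at least for rings (compare \cite{Li} and \cite[Section 4]{CC}).

\begin{lemma}\label{basic}
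Suppose that $N$ is Cohen-Macaulay. Then:
\begin{enumerate}[(i)]
\item $\dim R/\fp=d$ for every associated prime $\fp$ of $M$.
\item $\cR(I^k,M)$ is Cohen-Macaulay for all $k\geq1$.
\item $\cF$ is Cohen-Macaulay and $M\to\RG(Y,\cF)$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $x\in M$ have annihilator $\fp$. The submodule $Ax\simeq\cR(I(R/\fp))$ of $N$ has dimension at most $\dim R/\fp+1$. It has dimension $d+1$ since $N$ is Cohen-Macaulay.

(ii) The ring $A$ is finite over its $k$-th Veronese subring, and $\cR(I^k,M)$ is a direct summand of $N$ over this subring.

(iii) For $y\in A_1$ we have $N_y=\Gamma(D_+(y),\cF)[y,y^{-1}]$, so $\cF$ is Cohen-Macaulay. Suppose that $Q=\RG_{A_+}(N)_0$ is non-zero. After localizing $R$ at a minimal prime of its support, we may assume that its cohomology has finite length. Then $Q=\RG_\fM(N)_0$ has cohomology only in degree $d+1$. Also $I\neq R$, so $d\geq1$, and $H^0_\fm(M)=0$ by (i). Hence $H^{d+1}(Q)=H^d(Y,\cF)=0$ by the bound on the closed fiber, a contradiction.
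\end{proof}

The following assumptions are in force until the end of Section \ref{s3}.

\begin{setting}\label{set}
The ring $R$ is CM-excellent, $M$ is unmixed of dimension $d\geq1$, and $\cR(I_\fp,M_\fp)$ is Cohen-Macaulay for all primes $\fp\neq\fm$. Moreover $\fm\cO_Y=\cO_Y(-E)$ for an effective Cartier divisor $E$.
\end{setting}

We write $e$ for a local equation of $E$. Since $H^0_\fm(N)=0$, the element $e$ is $\cF$-regular. So the sheaf associated with $\fm^bN$ is $\cF(-bE)$.

\begin{proposition}\label{annihilate}
There are positive integers $c_0$, $k_0$ and $k(b)$, for $b\geq0$, with the following properties.
\begin{enumerate}[(i)]
\item $\RG_{A_+}(\fm^bN)_q=0$ for all $b\geq0$ and $q\geq k_0$.
\item For $s\leq d$ and $b\geq0$, the natural map
$H^s_\fM(\fm^{b+c_0}N)_q\to H^s_\fM(\fm^bN)_q$
is zero if $q=0$ or $q\leq-k(b)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $v$ be a new variable. The module $\bigoplus_b\fm^bNv^b$ is finitely generated over $\bigoplus_b\fm^bAv^b$, and this algebra is generated over $R[\fm v]$ by $It$. Serre's theorems, applied to the grading by $t$, give (i). They also show that
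$$H=\bigoplus_{b\geq0}H_b,\qquad H_b=\bigoplus_sH^s_{A_+}(\fm^bN)_0,$$
is a finitely generated graded $R[\fm v]$-module.

\emph{The case $q=0$.} By Lemma \ref{basic}(iii), $H_\fp=0$ for $\fp\neq\fm$. Hence $\fm^lH=0$ for some $l$, and $H^s_\fM(\fm^bN)_0=H^s_{A_+}(\fm^bN)_0$. Choose $b_0$ with $H_{b+l}=(\fm^lv^l)H_b$ for $b\geq b_0$. The natural map $H_{b+l}\to H_b$ sends $(xv^l)h$ to $xh=0$ for $x\in\fm^l$ and $h\in H_b$. It is therefore zero for $b\geq b_0$, and every $c_0\geq b_0+l$ works for $q=0$.

\emph{The case $q<0$.} The assertion can be checked after base change to $\widehat R$. The module $\widehat M$ is equidimensional because $R$ is universally catenary \cite[Theorem 31.7]{Ma}. The base change of $\cF$ is Cohen-Macaulay outside $E$ because the formal fibers of $R$ are Cohen-Macaulay. So we may assume that $R$ has a normalized dualizing complex $\omega^\bullet$. Put $\cD=\mathbf R\mathcal Hom(\cF,\pi^!\omega^\bullet)$.

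Near each point of $\Supp\cF\setminus E$, the complex $\cD$ has exactly one non-zero cohomology sheaf. Its degree can be read off at the generic points of $\Supp\cF$. These lie over the minimal primes of $M$, where $\pi$ is an isomorphism, so the degree is $-d$. After enlarging $c_0$ we thus have $e^{c_0}\cH^{-j}(\cD)=0$ for all $j<d$.

Let $a>0$. By \eqref{triangle}, local duality and Grothendieck duality \cite{Ha}, the module
$$H^s_\fM(\fm^bN)_{-a}=H^{s-1}_\fm\big(\RG(Y,\cF(-bE)(-a))\big)$$
is the Matlis dual of $H^{1-s}(Y,\cD(bE)(a))$. If $a$ is large in terms of $b$, Serre vanishing identifies the latter with $H^0(Y,\cH^{1-s}(\cD)(bE)(a))$, and likewise for $b+c_0$. The map in (ii) is then dual to the map on sections induced by multiplication by $e^{c_0}$ on $\cH^{1-s}(\cD)$. This is zero since $s-1<d$.
\end{proof}

\section{D\'ecalage of Koszul complexes}\label{s3}

In this section we construct Cohen-Macaulay modules over $\cR(J)$ by prescribing their Koszul complexes. We begin with the behavior of d\'ecalage under local cohomology.

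\begin{lemma}\label{decalage}
Let $\fb$ be an ideal of $R$, possibly zero. Let $(K,\delta)$ be a bounded complex of $R$-modules with a decreasing filtration by subcomplexes $K\langle b\rangle$, $b\in\mathbb Z$. Assume that the terms of each $K\langle b\rangle/K\langle b+1\rangle$ are $\fb$-power torsion. Define a subcomplex $D$ by
$$D^i=\{x\in K\langle i\rangle^i:\delta x\in K\langle i+1\rangle^{i+1}\}.$$
Then $H^i_\fb(D)\simeq\im\big(H^i_\fb(K\langle i\rangle)\to H^i_\fb(K\langle i-1\rangle)\big)$ for all $i$.
\end{lemma}
\begin{proof}
Put $P_b=D\cap K\langle b\rangle$. Then $P_b^j=K\langle b\rangle^j$ for $j<b$, and $P_b^j=D^j$ for $j\geq b$. Hence $D/P_b$ is concentrated in degrees less than $b$. Also $H^j(K\langle b\rangle/P_b)=0$ for $j\leq b$: for $j=b$, an element $x\in K\langle b\rangle^b$ with $\delta x\in D^{b+1}$ lies in $D^b$.

The quotients $D/P_b$, $P_{b-1}/P_b$ and $K\langle b\rangle/P_b$ have $\fb$-power torsion terms, so their local cohomology equals their cohomology. The long exact sequences show that $H^i_\fb(P_{i-1})\simeq H^i_\fb(D)$ and $H^i_\fb(P_i)\simeq H^i_\fb(K\langle i\rangle)$. They also show that in
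$$H^i_\fb(P_i)\longrightarrow H^i_\fb(P_{i-1})\longrightarrow H^i_\fb(K\langle i-1\rangle)$$
the first map is surjective and the second is injective.
\end{proof}

Fix $k\geq1$ and $f_1,\ldots,f_u\in I^k$. From now on $K$ is the Koszul complex of $ft=(f_1t,\ldots,f_ut)$ on $\cR(I^k,M)$. Its part of internal degree $n\geq0$ has the terms
$$K_n^{-j}=\textstyle\bigwedge^jR^u\otimes I^{k(n-j)}M\quad(0\leq j\leq n),$$
and its other terms are zero. The differential is $\delta=\sum_l(f_lt)\partial_l$, where $\partial_l:K_n^{-j}\to K_{n-1}^{-j+1}$ is contraction with the $l$-th dual basis vector. The next lemma is modelled on the approximation complexes of Herzog, Simis and Vasconcelos \cite{HSV}.

\begin{lemma}\label{approx}
Let $B$ be a graded $R$-subalgebra of $\cR(I^k)$. Let $D\subseteq K$ be a graded subcomplex of $B$-modules which is stable under all $\partial_l$. Assume that $K/D$ is $\fm$-power torsion and that $H^i_\fm(D)=0$ for $i\leq0$. Put $G=R[ft]\cdot D^0\subseteq\cR(I^k,M)$. Then $\Kos(ft;G)\simeq D$ in the derived category of $B$-modules.
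\end{lemma}
\begin{proof}
Let $S=R[T_1,\ldots,T_u]$ with $\deg T_l=1$. Give $S\otimes_RK$ the differential $\delta-\sum T_l\partial_l$. This is the Koszul complex of the regular sequence $f_lt-T_l$ on $\cR(I^k,M)[T]$. So it resolves $\cR(I^k,M)$, on which $T_l$ acts as $f_lt$.

By assumption $L=S\otimes_RD$ is a subcomplex. Its part of degree $n$ has a finite filtration by subcomplexes with quotients $S_a\otimes_RD_{n-a}$. Hence $H^i_\fm(L)=0$ for $i\leq0$.

Since $K/D$ is $\fm$-power torsion, so are the modules $H^i(L)$ for $i<0$ and the kernel of $H^0(L)\to\cR(I^k,M)$. If $i<0$ were minimal with $H^i(L)\neq0$, we would get $H^i_\fm(L)=H^i(L)\neq0$. So $L$ resolves $H^0(L)$, and $H^0_\fm(H^0(L))=0$. Thus $H^0(L)$ is isomorphic to its image $G$. Finally, $T_1,\ldots,T_u$ is a regular sequence on the terms of $L$, so
$\Kos(ft;G)\simeq\Kos(T;L)\simeq L/(T)L=D$.
\end{proof}

We regard the $f_l$ as sections of $\cO_Y(k)$ and denote their zero scheme by $C$.

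\begin{definition}
The sequence $f_1,\ldots,f_u$ is \emph{admissible} for $M$ if $u\in\{d-1,d\}$, the set $C\cap E\cap\Supp\cF$ is finite, and $f_1,\ldots,f_u,e$ is an $\cF_y$-regular sequence at each point $y$ of this set. For $u=d$ this just says that the set is empty.
\end{definition}

Let $f$ be admissible and put $\cF_C=\cF\otimes\cO_C$. All closed points of $Y$ lie on $E$. Therefore the Koszul complex of $f$ on $\cF$ resolves $\cF_C$, the element $e$ is $\cF_C$-regular, and $\Supp\cF_C$ is finite over $R$. Put $\Lambda_n=\Gamma(Y,\cF_C(kn))$ for $n\geq0$; then $H^0_\fm(\Lambda_n)=0$. Let $K_n^+$ be the complex obtained from $K_n$ by adding $\Lambda_n$ in degree $1$, with the restriction map $\delta:I^{kn}M\to\Lambda_n$. If $u=d$, then $K_n^+=K_n$.

\begin{proposition}\label{prozero}
Let $c\geq2$ be sufficiently large, and let $k$ be sufficiently large in terms of $c$. Put $\fq=\fm^c$. For every admissible sequence $f_1,\ldots,f_u\in I^k$ the following hold.
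\begin{enumerate}[(i)]
\item $\fq^bK_n^+$ is exact for $n>u$ and $b\geq0$.
\item $H^i_\fm(\fq^{b+1}K_n^+)\to H^i_\fm(\fq^bK_n^+)$ is zero for $i\leq d-u$, $0\leq b\leq d$ and $n\geq 0$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the notation of Proposition \ref{annihilate}, take $c\geq(d+1)c_0$, and take $k\geq k_0$ with $k\geq k(a)$ for all $a\leq c(d+1)$.

For $a\geq0$ let $L$ be the Koszul complex of $f_1t^k,\ldots,f_ut^k\in A_k$ on $\fm^aN$. Then $L_{kn}=\fm^aK_n$. The complex $\widetilde L(kn)$ resolves $\cF_C(-aE)(kn)=\fm^a\cF_C(kn)$, whose support is affine. So \eqref{triangle} gives
$$\fm^aK_n^+\simeq\RG_{A_+}(L)_{kn},$$
compatibly with the inclusions as $a$ varies. The right side has a filtration whose $u+1$ graded pieces are
$$\textstyle\bigwedge^jR^u\otimes\RG_{A_+}(\fm^aN)_{k(n-j)}[j],\qquad0\leq j\leq u.$$
The pieces with $n>j$ vanish, which proves (i).

The module $H^i_\fm$ of the $j$-th piece is a sum of copies of $H^{i+j}_\fM(\fm^aN)_{k(n-j)}$, and $i+j\leq d$ when $i\leq d-u$. By Proposition \ref{annihilate}, passing from $a+c_0$ to $a$ induces zero on $H^i_\fm$ of every piece, provided $a\leq c(d+1)$. A composite of $u+1$ such maps therefore induces zero on $H^i_\fm$ of the whole complex. The map in (ii) factors through such a composite.
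\end{proof}

We come to the central result. By convention $\fq^l=R$ for $l\leq0$.

\begin{theorem}\label{key}
Let $c$, $k$ and $\fq$ be as in Proposition \ref{prozero}, and let $f_1,\ldots,f_u\in I^k$ be admissible. Put $\fa=\fq I^k$ and $J=(f_1,\ldots,f_u)+\fa$.
\begin{enumerate}[(a)]
\item If $u=d$, then $\cR(J,M)$ is Cohen-Macaulay.
\item Suppose that $u=d-1$ and $\depth M\geq2$. Let $G\subseteq M[t]$ be generated over $R[ft]$ by the elements $xt^n$, $n\geq 0$, such that $x\in\fq^{n-1}I^{kn}M$ and the image of $x$ in $\Lambda_n$ lies in $\fq^n\Lambda_n$. Then $G$ is a finitely generated Cohen-Macaulay $\cR(J)$-module containing $\cR(J,M)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\ep=d-u\in\{0,1\}$ and $B=\cR(\fa)$, so that $\cR(J)=B[ft]$. Filter $K_n^+$ by $K_n^+\langle b\rangle=\fq^{n+b-\ep}K_n^+$. The d\'ecalage $D_n^+$ of Lemma \ref{decalage} has the terms
$$D_n^{+,i}=\{x\in\fq^{n+i-\ep}K_n^{+,i}:\delta x\in\fq^{n+i+1-\ep}K_n^{+,i+1}\}.$$
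The sum $D^+=\bigoplus_{n\geq0}D^+_n$ is a complex of graded $B$-modules. Let $D\subseteq K$ be its part in cohomological degrees $\leq0$, and let $\Lambda'=D^{+,1}=\bigoplus_n\fq^n\Lambda_n$. We have an exact sequence
\begin{equation}\label{DD}
0\longrightarrow\Lambda'[-1]\longrightarrow D^+\longrightarrow D\longrightarrow0,
\end{equation}
in which $\Lambda'=0$ if $\ep=0$.

Put $G=R[ft]\cdot D^0$. If $\ep=0$, then $D^0=\cR(\fa,M)$ and $G=\cR(J,M)$. If $\ep=1$, then $G$ is the module in (b), and $\cR(\fa,M)\subseteq D^0\subseteq M+B\cdot I^kMt$. In both cases $G$ is a finitely generated $\cR(J)$-module between $\cR(J,M)$ and $M[t]$, so it has dimension $d+1$. We must show that its depth at the homogeneous maximal ideal $\fM'$ of $\cR(J)$ is at least $d+1$.

\smallskip
\emph{Step 1: $D_n^+$ is exact for $n>u$, and $H^i_\fm(D^+)=0$ for $i\leq\ep$.}
The first assertion follows from Proposition \ref{prozero}(i) and Lemma \ref{decalage} with $\fb=0$. Now let $n\leq u$ and $i\leq\ep$, and put $l=n+i-\ep\leq d$. By Lemma \ref{decalage},
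$$H^i_\fm(D_n^+)\simeq\im\big(H^i_\fm(\fq^lK_n^+)\to H^i_\fm(\fq^{l-1}K_n^+)\big).$$
If $l\geq1$, this is zero by Proposition \ref{prozero}(ii). Suppose $l\leq0$, that is, $i\leq\ep-n$. The complex $K_n^+$ starts in degree $-n$ with a sum of copies of $M$, which has depth at least $1+\ep$. Its later terms have no $\fm$-torsion. Hence $H^i_\fm(K_n^+)=0$, and the image is again zero.

\smallskip
\emph{Step 2: $D$ is stable under the contractions $\partial_l$.}
Let $x\in D_n^i$ with $i\leq-1$. Then $\partial_lx\in\fq^{n+i-\ep}K_{n-1}^{i+1}$, as required. The condition on $\delta\partial_lx$ follows from $\delta\partial_l=-\partial_l\delta$ if $i\leq-2$. For $i=-1$ it is empty unless $\ep=1$ and $n\geq2$.

In that case write $x=(x_1,\ldots,x_u)$. We know that $\sum f_lx_l\in\fq^{n-1}I^{kn}M$, and we need the image of each $x_l$ in $\Lambda_{n-1}$ to lie in $\fq^{n-1}\Lambda_{n-1}$. This can be checked at the closed points $y$ of $\Supp\cF_C$. There $f$ is a regular sequence on $\cF_y/e^{c(n-1)}\cF_y$, so the relation above gives $x_l\in(f)\cF_y+e^{c(n-1)}\cF_y$, as needed.

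\smallskip
\emph{Step 3: the depth of $G$.}
Step 1 and \eqref{DD} give $H^i_\fm(D)=0$ for $i\leq0$. Also $D_n\supseteq\fq^{n+1}K_n$. So Lemma \ref{approx} applies, and $\Kos(ft;G)\simeq D$.

Let $\fN=\fm+B_+$. The cohomology of $D^+$ lies in internal degrees at most $u$, so it is $B_+$-power torsion. Hence $H^i_\fN(D^+)=H^i_\fm(D^+)=0$ for $i\leq\ep$.

The invertible sheaf $\fa\cO_Y$ is trivial on the semilocal scheme $\Supp\cF_C$. Consequently $\Lambda'\simeq\Lambda_0[T]$, and $\RG_{B_+}(\Lambda')=\RG_{(T)}(\Lambda_0[T])$ is a direct sum of copies of $\Lambda_0$ placed in degree $1$. As $H^0_\fm(\Lambda_0)=0$, we get $H^i_\fN(\Lambda')=0$ for $i\leq1$.

By \eqref{DD}, $H^i_\fN(D)=0$ for $i\leq\ep$. The ideal $\fM'$ is generated by $\fN$ and $ft$, and $ft$ kills the Koszul homology. Therefore
$$H^i_{\fM'}(\Kos(ft;G))=0\qquad\text{for }i\leq\ep.$$
Let $g=\depth G_{\fM'}$. The lowest term of the hypercohomology spectral sequence gives
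$$H^{g-u}_{\fM'}(\Kos(ft;G))\simeq\big(0:_{H^g_{\fM'}(G)}(ft)\big),$$
which is non-zero because $H^g_{\fM'}(G)$ is a non-zero $\fM'$-power torsion module. Thus $g>u+\ep=d$.
\end{proof}

\section{Arithmetic Macaulayfication of coherent sheaves}\label{s4}

We now apply Theorem \ref{key}(a). It allows us to extend an arithmetic Macaulayfication across the closed point of a local scheme.

\begin{proposition}\label{local}
Let $(R,\fm)$ be a CM-excellent local ring and let $M_1,\ldots,M_s$ be non-zero unmixed finitely generated modules. Let $I_0\subseteq\fm$ be an ideal contained in no associated prime of any $M_j$. Assume that $\cR(I_0,M_j)_\fp$ is Cohen-Macaulay for all $j$ and all primes $\fp\neq\fm$ of $R$. Then there is an ideal $J\subseteq\fm$ which agrees with a positive power of $I_0$ on the punctured spectrum, such that every $\cR(J,M_j)$ is Cohen-Macaulay.
\end{proposition}
\begin{proof}
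Put $I=\fm I_0$. Then $\fm\cO_Y$ is invertible on the blowing up $Y$ of $I$, so Setting \ref{set} holds for every $M_j$. Let $d_j=\dim M_j$, $N_j=\cR(I,M_j)$ and $W_j=E\cap\Supp\widetilde{N_j}$. Recall that $\dim W_j\leq d_j-1$.

Let $r=\max d_j$. We choose homogeneous elements $y_r,\ldots,y_1\in A_+$, in this order, such that
$$y_iN_j=0\ \text{ if }i>d_j,\qquad\dim\big(W_j\cap V_+(y_i,\ldots,y_{d_j})\big)\leq i-2\ \text{ if }i\leq d_j.$$
Here the empty set has dimension $-1$. Suppose $y_r,\ldots,y_{i+1}$ are chosen. For $d_j\geq i$, the set $W_j\cap V_+(y_{i+1},\ldots,y_{d_j})$ has dimension at most $i-1$. Its components of dimension $i-1$ lie in no $W_l$ with $d_l<i$. So their homogeneous primes do not contain $A_+\cap\bigcap_{d_l<i}\Ann_AN_l$. Homogeneous prime avoidance gives $y_i$ in this ideal and outside these primes.

Choose $c$ and $k$ as in Proposition \ref{prozero} for all the $M_j$, with $k$ divisible by the degrees of the $y_i$. Let $f_it^k$ be the power of $y_i$ of degree $k$, and put
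$$J=(f_1,\ldots,f_r)+\fm^cI^k.$$
This ideal agrees with $I_0^k$ on the punctured spectrum. For each $j$, the sequence $f_1,\ldots,f_{d_j}$ is admissible for $M_j$, and the remaining $f_i$ kill $M_j$. Hence $\cR(J,M_j)$ is Cohen-Macaulay by Theorem \ref{key}(a).
\end{proof}

\begin{lemma}\label{glue}
Let $X$ be a Noetherian scheme, $\cI$ a coherent ideal and $x\in V(\cI)$. Let $J$ be a proper ideal of $\cO_{X,x}$ which agrees with $\cI_x^k$ on the punctured spectrum, where $k\geq1$. Then there is a coherent ideal $\cJ$ such that $\cJ_x=J$, $\cJ=\cI^k$ outside $\overline{\{x\}}$, and $V(\cJ)=V(\cI)$.
\end{lemma}
\begin{proof}
Let $\alpha:X\setminus\overline{\{x\}}\to X$ and $\beta:\Spec\cO_{X,x}\to X$ be the natural maps. Take for $\cJ$ the intersection of the kernels of
$$\cO_X\to\alpha_*\alpha^*(\cO_X/\cI^k)\quad\text{and}\quad\cO_X\to\beta_*(\cO_{X,x}/J)^\sim.$$
At $x$ the second kernel is $J$, and the first contains $J$. Outside $\overline{\{x\}}$ the first kernel is $\cI^k$, and the second contains $\cI^k$. Both $V(\cJ)$ and $V(\cI)$ contain $\overline{\{x\}}$, so they are equal.
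\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For a coherent ideal $\cI$ with $V(\cI)=Z$, let $\Sigma(\cI)$ be the set of $x\in X$ such that some $\cR(\cI_x,\cM_{j,x})$ is not Cohen-Macaulay. It is contained in $Z$. It is the inverse image of $\bigcup_j\nCM(\cR(\cI,\cM_j))$ under the vertex section $X\to\Spec_X\cR(\cI)$. Schemes of finite type over $X$ are CM-excellent, and coherent sheaves on them have closed non-Cohen-Macaulay loci \cite[Remark 1.5 and \S2.8]{Ce}. So $\Sigma(\cI)$ is closed.

Choose $\cI$ with $\Sigma(\cI)$ minimal, and suppose that $x$ is a generic point of $\Sigma(\cI)$. Proposition \ref{local} applies to $\cI_x$ and the non-zero stalks $\cM_{j,x}$. Extend the resulting ideal to $\cJ$ by Lemma \ref{glue}. Then $x\notin\Sigma(\cJ)$, and $\Sigma(\cJ)\subseteq\Sigma(\cI)$ by Lemma \ref{basic}(ii). This contradicts minimality, so $\Sigma(\cI)$ is empty. The statements about the strict transforms follow from Lemma \ref{basic}(iii).
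\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
$(a)\Rightarrow(b)$. The sheaf $\cM$ is unmixed by Lemma \ref{basic}(i). The vertex section makes $\Supp\cM$ a closed subscheme of the support of the Cohen-Macaulay module $\cR(\cI,\cM)$. Every closed subscheme of the support of a coherent Cohen-Macaulay module is CM-excellent \cite[Remark 1.4]{Ce}.

$(b)\Rightarrow(c)$. The set $\nCM(\cM)$ is closed. It contains no associated point of $\cM$, since these are generic points of $\Supp\cM$. Apply Theorem \ref{main2} on the closed subscheme defined by $\Ann\cM$, with $Z=\nCM(\cM)$, and take the inverse image of the ideal in $\cO_X$.

$(c)\Rightarrow(a)$. The sheaf $\cM$ is Cohen-Macaulay at the generic points of its support.
\end{proof}

Quotients of Cohen-Macaulay rings are characterized in \cite[Theorem 1.3]{CC} in the local case and in \cite{K3} in general. We obtain the corresponding statement for schemes. A \emph{codimension function} on $X$ is a map $\gamma:X\to\mathbb Z$ which increases by one under each immediate specialization.

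\begin{corollary}
A Noetherian scheme $X$ is a closed subscheme of a Cohen-Macaulay Noetherian scheme if and only if it is CM-excellent and has a codimension function.
\end{corollary}
\begin{proof}
If $X$ is closed in a Cohen-Macaulay scheme $W$, then $X$ is CM-excellent and $x\mapsto\dim\cO_{W,x}$ is a codimension function.

Conversely, use a primary decomposition to write $X$ as the schematic union of finitely many closed subschemes $X_i$, each with a single associated point $\xi_i$. Choose a codimension function $\gamma$ and an integer $n$ with $0\leq\gamma(\xi_i)\leq n$ for all $i$. Let $X'\subseteq\mathbb A^n_X$ be the schematic union of the $X_i\times\mathbb A^{\gamma(\xi_i)}$, embedded by the first coordinates. It contains the zero section $X$. By the dimension formula,
$$w\mapsto\gamma(x)+n-\operatorname{trdeg}_{\kappa(x)}\kappa(w),\qquad x\text{ the image of }w\text{ in }X,$$
is a codimension function on $\mathbb A^n_X$. It takes the value $n$ at every associated point of $X'$, so $\cO_{X'}$ is unmixed. By Theorem \ref{main1}, $X'$ is the vertex of a Cohen-Macaulay scheme $\Spec_{X'}\cR(\cI)$.
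\end{proof}

The ideal in Theorem \ref{main1}(c) cannot be chosen compatibly with smooth base change. Such a choice would be invariant under every $\mathbb G_m$-action, and the next example rules this out.

\begin{example}\label{nonfunctorial}
Let $\kappa$ be a field and $R=\kappa[x,y,z,w]/\big((x,y)\cap(z,w)\big)$. The non-Cohen-Macaulay locus is the origin. Grade $R$ by $\deg x=\deg y=1$ and $\deg z=\deg w=0$. A homogeneous ideal $I$ which vanishes exactly at the origin is a sum $I_1\oplus I_2$ of non-zero ideals $I_1\subseteq(x,y)$ and $I_2\subseteq(z,w)$. Since $I_1I_2=0$, the blowing up of $I$ is disconnected. As $\Spec R$ is connected, Lemma \ref{basic}(iii) shows that $\cR(I)$ is not Cohen-Macaulay.
\end{example}

\section{Normal arithmetic Macaulayfication}\label{s5}

To obtain normality we use Theorem \ref{key}(b) with a sequence which cuts out a regular curve. The required Bertini statement concerns only the closed fiber, and it holds over every residue field.

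\begin{lemma}\label{bertini}
Let $V$ be a reduced projective scheme of pure dimension $r\geq1$ over a field $\kappa$. Let $\mathcal L$ be an ample line bundle and $V^\circ$ a dense open subset. For arbitrarily large $k$ there are $r$ sections of $\mathcal L^k$ whose common zero scheme is finite, reduced and contained in $V^\circ$.
\end{lemma}
\begin{proof}
We may assume that $V^\circ$ is regular.

Suppose first that $\kappa$ is infinite, and embed $V$ by a very ample power $\mathcal L^k$. We recall the classical argument that a general hyperplane section of a regular locally closed subscheme $W$ of pure dimension $w$ is regular. At each geometric point of $W$, the linear forms map onto the fiber of the sheaf of first principal parts of $\cO_W(1)$ over $\kappa$. This fiber has dimension at least $w+1$. Counting dimensions, a general linear form $h$ has a nowhere vanishing first jet on $W$. In particular $h\notin\fm_x^2$ at all closed points $x\in W$, as required. Apply this $r$ times, starting with $W=V^\circ$. At each step also require $h$ to lower the dimension of what remains of $V\setminus V^\circ$.

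Suppose now that $\kappa$ is finite of characteristic $p$. Then $V$ is geometrically reduced. By Kedlaya \cite[Theorem 1]{Ke}, there are sections $y_0,\ldots,y_r$ of a power of $\mathcal L$ defining a finite morphism $V\to\mathbb P^r_\kappa$ which is \'etale over $\{y_0\neq0\}$ and maps $V\setminus V^\circ$ into $\{y_0=0\}$. For any power $q>1$ of $p$, take the sections $y_i^q-y_iy_0^{q-1}$, $1\leq i\leq r$. They define the inverse image of a finite \'etale subscheme of $\{y_0\neq0\}$.
\end{proof}

\begin{proposition}\label{localnormal}
Let $(R,\fm)$ be a normal local domain which is CM-excellent and Nagata. Let $0\neq I_0\subseteq\fm$ be an ideal such that $\cR(I_0)_\fp$ is normal and Cohen-Macaulay for all primes $\fp\neq\fm$ of $R$. Then there is an ideal $J'\subseteq\fm$ which agrees with a positive power of $I_0$ on the punctured spectrum, such that $\cR(J')$ is normal and Cohen-Macaulay.
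\end{proposition}
\begin{proof}
If $d=\dim R=1$, take $J'=\fm$. Assume $d\geq2$, so that $\depth R\geq2$. For a non-zero ideal $\fb$, the normalization of $\cR(\fb)$ is $\bigoplus_n\overline{\fb^n}t^n$, where the bar denotes integral closure. It is finite over $\cR(\fb)$ since $R$ is Nagata. Hence, for a suitable $l$, its $l$-th Veronese subring is $\cR(\overline{\fb^l})$.

Apply this to $\fb=\fm I_0$ and put $I=\overline{\fb^l}$. Then $Y=\Proj\cR(I)$ is normal, $\fm\cO_Y$ is invertible, and $I$ agrees with $I_0^l$ on the punctured spectrum. So Setting \ref{set} holds with $M=R$ and $\cF=\cO_Y$.

Since $R$ is universally catenary, $V=E_{\rm red}$ has pure dimension $d-1$. Let $V^\circ$ be the open set where $V$ is regular and is defined in $Y$ by one equation $\tau$. It is dense because $Y$ is normal. Fix $c$ as in Proposition \ref{prozero}. For large $k$ the map $I^k\to H^0(V,\cO_V(k))$ is surjective. By Lemma \ref{bertini} we can therefore find $k$ as in Proposition \ref{prozero} and $f_1,\ldots,f_{d-1}\in I^k$ with the following property:
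\begin{equation}\label{transversal}
\begin{gathered}
C\cap E\text{ is finite, and at each }y\in C\cap E\text{ the ring }\cO_{Y,y}\text{ is regular,}\\
\text{with regular system of parameters }f_1,\ldots,f_{d-1},\tau.
\end{gathered}
\end{equation}
At such a point $e$ is a unit times a power of $\tau$, so $f$ is admissible. Let $\fq$, $\fa$, $J$ and $G$ be as in Theorem \ref{key}(b), and put $A'=\cR(J)$. We show that $G$ is the normalization $\overline{A'}$ of $A'$.

\smallskip
\emph{Step 1: $G\subseteq\overline{A'}$.}
Let $xt^n$, $n\geq1$, be one of the generators of $G$. Trivialize $\cO_Y(k)$ near a closed point $y$ of $Y$. Then $J\cO_{Y,y}$ becomes $(f,e^c)$, and $x=e^{c(n-1)}x'$ with $x'\in\cO_{Y,y}$. If $y\notin C$, then $(f,e^c)$ is the unit ideal. If $y\in C$, then $x\in(f,e^{cn})$ and $e$ is regular modulo $(f)$, so $x'\in(f,e^c)$. In both cases $x\in J^n\cO_{Y,y}$. Every valuation ring between $R$ and its fraction field contains some $\cO_{Y,y}$, because $Y$ is proper and birational over $R$. Hence $x\in\overline{J^n}$.

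\smallskip
\emph{Step 2: $A'$ is regular in codimension one.}
Let $P$ be a prime of height one. If $P\cap R=\fp\neq\fm$, then $A'_P$ is a localization of the normal ring $\cR(I^k)_\fp$.

Assume $\fm\subseteq P$. Then $P$ is minimal over $\fm A'$, hence homogeneous, and $\dim A'/P=d$ by catenarity. The ring $A'/(\fm,\fa t)$ is generated over $R/\fm$ by $d-1$ elements. So there are $x\in\fq$ and $z\in I^k$ with $xzt\notin P$.

The blowing up of $\fa=\fq I^k$ is $Y$, so $U=R[\fa/xz]$ is the ring of an affine chart of $Y$. On this chart $x$ generates $\fq U$ and $z$ generates $I^kU$. Put $g_i=f_i/z\in U$. Then $A'[1/xzt]$ is a Laurent polynomial ring over
$$U'=R[J/xz]=U[g_1/x,\ldots,g_{d-1}/x].$$
It suffices to show that $U'$ is regular at every prime containing $\fm$. Such a prime contains $x$ and all the $g_i$, so it lies over a point $y\in C\cap E$. By \eqref{transversal}, $x,g_1,\ldots,g_{d-1}$ is a regular sequence in $\cO_{Y,y}$. Hence
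$$U'\otimes_U\cO_{Y,y}=\cO_{Y,y}[T_1,\ldots,T_{d-1}]/(xT_1-g_1,\ldots,xT_{d-1}-g_{d-1}).$$
At any prime of $\cO_{Y,y}[T]$ over $\fm_y$, the $g_i$ are part of a regular system of parameters. Since $c\geq2$ we have $x\in\fm_y^2$, so the same holds for the $xT_i-g_i$. The quotient is therefore regular at these primes.

\smallskip
\emph{Step 3: conclusion.}
The $A'$-module $G$ is torsion-free and Cohen-Macaulay, so it is the intersection of its localizations at the primes $P$ of height one. By Steps 1 and 2,
$$G\subseteq\overline{A'}\subseteq\bigcap_PA'_P\subseteq\bigcap_PG_P=G.$$
Thus $\overline{A'}=G$ is Cohen-Macaulay. A suitable Veronese subring of it is $\cR(J')$ with $J'=\overline{J^{l'}}\subseteq\fm$. This subring is normal, and it is Cohen-Macaulay by the argument of Lemma \ref{basic}(ii). On the punctured spectrum $J'$ agrees with $I_0^{lkl'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
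For a coherent ideal $\cI$ with $V(\cI)=Z$, let $\Sigma(\cI)\subseteq Z$ be the set of $x$ such that $\cR(\cI_x)$ is not both normal and Cohen-Macaulay. Since $X$ is Nagata, the quotient of the normalization of $\cR(\cI)$ by $\cR(\cI)$ is a coherent graded $\cR(\cI)$-module. The ring $\cR(\cI_x)$ is normal exactly when this module vanishes at the vertex over $x$. Together with the argument for Theorem \ref{main2}, this shows that $\Sigma(\cI)$ is closed. Veronese subrings of normal graded domains are normal, so $\Sigma(\cI^k)\subseteq\Sigma(\cI)$.

Choose $\cI$ with $\Sigma(\cI)$ minimal. If $\Sigma(\cI)$ had a generic point $x$, then Proposition \ref{localnormal} and Lemma \ref{glue} would give $\cJ$ with $V(\cJ)=Z$ and $\Sigma(\cJ)\subseteq\Sigma(\cI)\setminus\{x\}$. So $\Sigma(\cI)$ is empty. The blowing up is normal because $\cR(\cI)$ is, and Lemma \ref{basic}(iii) gives the remaining assertions.
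\end{proof}

Normal Macaulayfications which preserve the regular locus are asked for in \cite[\S4.1]{Go}. The next corollary provides them for reduced quasi-excellent schemes.

\begin{corollary}\label{normalmac}
Let $X$ be a reduced quasi-excellent Noetherian scheme. There is a projective birational morphism $\pi:Y\to X$ such that $Y$ is normal and Cohen-Macaulay, $R^i\pi_*\cO_Y=0$ for $i>0$, and $\pi$ is an isomorphism over the locus where $X$ is normal and Cohen-Macaulay.
\end{corollary}
\begin{proof}
The normalization $X^\nu$ is finite over $X$ and excellent \cite[Proposition 2.7]{Ce}. Apply Theorem \ref{main3} to $X^\nu$ with $Z=\nCM(\cO_{X^\nu})$.
\end{proof}

In dimension two, the $\fm$-primary ideals with normal Cohen-Macaulay Rees algebra are the $p_g$-ideals of Okuma, Watanabe and Yoshida \cite{OWY2}. Their existence is proved in \cite{OWY1,Pu1,Pu2} under assumptions on a coefficient field. Taking $Z=\{\fm\}$ in Theorem \ref{main3} removes these assumptions and the restriction on the dimension.

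\begin{corollary}
Let $(R,\fm)$ be an excellent normal local domain of positive dimension. There is an $\fm$-primary ideal with normal Cohen-Macaulay Rees algebra if and only if $R$ is Cohen-Macaulay on the punctured spectrum. In particular, such an ideal exists whenever $\dim R\leq3$.\qed
\end{corollary}

\end{document}
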